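\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hh}{\widehat{h}}

\begin{document}

\title[Schneider's conjecture at multiplicative primes]{A power saving for Schneider's conjecture at multiplicative primes}
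\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\bQ$ be an elliptic curve whose $j$-invariant is not integral at $p$.
We show that the cyclotomic $p$-adic height is degenerate on at most
$O(X^{2/3+\varepsilon})$ of the quadratic twists $E^{d}$ with $|d|\leq X$ and analytic rank one.
The result is unconditional and needs no hypothesis on the Galois representations of $E$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The N\'eron--Tate pairing of an elliptic curve is non-degenerate because it is positive definite.
No such argument exists for $p$-adic heights, and their non-degeneracy is a basic open problem of Iwasawa theory even in rank one.
This paper solves the problem in rank one, at primes of non-split multiplicative reduction, for all quadratic twists of a given curve outside an exceptional set of size $O(X^{2/3+\varepsilon})$.

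We first fix the notation. Let
\[
E \colon y^{2}=x^{3}+Ax+B, \qquad A,B\in\bZ,
\]
be an elliptic curve. Our only hypothesis on the prime $p$, which may be $2$ or $3$, is
\begin{itemize}
\item[(a)] $\ord_{p}(j(E))<0$.
\end{itemize}
Thus $E$ has potentially multiplicative reduction at $p$, and has no complex multiplication.
For a square-free integer $d$, let $E^{d}$ be the quadratic twist of $E$ by $d$.
We identify $E^{d}(\bQ)$ with the subgroup of $E(\overline{\bQ})$ formed by the origin and the points with $x\in\bQ$ and $y\in\sqrt{d}\,\bQ$.

We write $\hh(P):=\lim_{n}h(x(nP))/n^{2}$ for the N\'eron--Tate height, where $h$ is the absolute logarithmic height.
We write $h_{p}$ for the cyclotomic $p$-adic height of Mazur and Tate (see \S\ref{sec:height}).
It is a quadratic form with values in $\bQ_{p}$.
At a prime of good ordinary or non-split multiplicative reduction, it is the height which occurs in the $p$-adic Birch and Swinnerton-Dyer conjecture.

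\begin{conjecture}[{Schneider \cite{Sch82}; see also \cite[Chapter II]{MTT86}}]\label{conj}
For an elliptic curve over $\bQ$ with good ordinary or non-split multiplicative reduction at $p$, the form $h_{p}$ is non-degenerate on the Mordell--Weil group modulo torsion.
\end{conjecture}

Bertrand proved in \cite{Ber82} the rank one case for curves with complex multiplication, and Burungale and Disegni proved in \cite{BD20} a generic non-vanishing theorem for CM abelian varieties.
Bertrand's argument uses that the canonical $p$-adic sigma function of a CM curve has algebraic Taylor coefficients, so it does not apply under (a).
Wuthrich studied in \cite{Wut04} the heights of specializations of sections of an elliptic surface.
For a Tate curve with algebraic $j$-invariant, the transcendence of the Tate period, and with it the non-vanishing of the $\mathcal{L}$-invariant over $\bQ$, was proved in \cite{BDGP96}.
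That theorem says nothing about heights of points.
We refer to \cite{Ban26} for a recent discussion of the conjecture.

Let $\cD(X)$ be the set of square-free integers $d$ with $|d|\leq X$ and $\ord_{s=1}L(E^{d},s)=1$.
For such $d$ the group $E^{d}(\bQ)$ has rank one, by Gross--Zagier \cite{GZ86} and Kolyvagin \cite{Kol90}.
We put
\[
\cB(X):=\{d\in\cD(X)\mid h_{p}\text{ is degenerate on }E^{d}(\bQ)/\mathrm{torsion}\}.
\]
Throughout the paper, implied constants may depend on $E$, $p$ and $\varepsilon$.

\begin{theorem}[\S\ref{sec:proof2}]\label{thm:main}
For every $\varepsilon>0$, we have
\[
\#\cB(X)\ll X^{2/3+\varepsilon}.
\]
\end{theorem}

\begin{remark}
Under the Lindel\"of hypothesis for the functions $L(E^{d},s)$, the exponent $2/3$ can be replaced by $1/2$ (see Remark \ref{rem:lindelof}).
\end{remark}

Theorem \ref{thm:main} rests on the following diophantine statement, in which no $L$-function appears.

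\begin{theorem}[\S\ref{sec:proof1}]\label{thm:count}
For $H\geq1$, there are $O(H)$ non-torsion points $P\in E(\overline{\bQ})$ satisfying
\[
x(P)\in\bQ,\qquad \hh(P)\leq H,\qquad h_{p}(P)=0.
\]
\end{theorem}

\begin{remark}\label{rem:limits}
Without the last condition, the number of such points has order $e^{2H}$.
On the other hand, the multiples of a single non-torsion point with $h_{p}(P)=0$ contribute $\gg H^{1/2}$.
The bound $o(H^{1/2})$ would therefore show that $\cB(X)$ is empty.
We do not reach this bound, and we do not prove Conjecture \ref{conj} for every curve.
We also do not treat primes of good reduction.
Finally, if $E^{d}$ has split multiplicative reduction at $p$, then Theorem \ref{thm:main} still applies to $h_{p}$, but the regulator of \cite{MTT86} is formed from a modified pairing, about which we prove nothing.
\end{remark}

Since the saving in Theorem \ref{thm:main} is a power of $X$, the classical non-vanishing theorems for $L'(E^{d},1)$ suffice to produce curves satisfying Conjecture \ref{conj}.

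\begin{theorem}[\S\ref{sec:proof3}]\label{thm:many}
For $X$ large, there are $\gg X^{1-\varepsilon}$ integers $d\in\cD(X)$ such that $E^{d}$ has non-split multiplicative reduction at $p$ and satisfies Conjecture \ref{conj}.
\end{theorem}

\begin{remark}
For the same reason, Theorem \ref{thm:main} applies to sparse families, such as twists by primes.
Suppose, for example, that $E$ has conductor $N$ and non-split multiplicative reduction at $p$.
Suppose also that a modular parametrization sending $\infty$ to the origin sends the cusp $0$ to a point outside $2E(\bQ)$.
By Birch's lemma (see \cite[\S2]{CLTZ15}), the twist $E^{-\ell}$ has analytic rank one for every prime $\ell>3$ such that $\ell\equiv3\pmod 4$ and all prime factors of $N$ split in $\bQ(\sqrt{-\ell})$.
Hence Conjecture \ref{conj} holds for $E^{-\ell}$ for all but $O(X^{2/3+\varepsilon})$ of these primes $\ell\leq X$.
\end{remark}

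Next we turn to $p$-adic $L$-functions.
Let $E'/\bQ$ have non-split multiplicative reduction at $p\geq5$, and let $L_{p}(E',s)$ be the $p$-adic $L$-function of \cite{MTT86}.
The interpolation formula reads $L_{p}(E',1)=2L(E',1)/\Omega_{E'}$, where $\Omega_{E'}$ is the real period.
If $E'$ has analytic rank one and $P\in E'(\bQ)$ is non-torsion, then Disegni's $p$-adic Gross--Zagier formula shows that $L_{p}'(E',1)$ is a non-zero multiple of $h_{p}(P)$ (see \cite{Dis17,Dis20}).
This gives the following result on the rank part of the conjecture of Mazur, Tate and Teitelbaum.

\begin{corollary}\label{cor:mtt}
Suppose that $p\geq5$.
Consider the square-free integers $d$ with $|d|\leq X$ such that $E^{d}$ has analytic rank at most one and non-split multiplicative reduction at $p$.
For all but $O(X^{2/3+\varepsilon})$ of them, we have
\[
\ord_{s=1}L_{p}(E^{d},s)=\ord_{s=1}L(E^{d},s)=\rank_{\bZ}E^{d}(\bQ).
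\]
For $\gg X^{1-\varepsilon}$ of them, the three numbers are equal to one.
\end{corollary}

\begin{proof}
The second equality is the theorem of Gross--Zagier and Kolyvagin.
The first follows from the interpolation formula in analytic rank zero, and from Disegni's formula when $d\in\cD(X)\setminus\cB(X)$.
It remains to apply Theorems \ref{thm:main} and \ref{thm:many}.
\end{proof}

\begin{remark}
A proof that the twists of analytic rank zero and one each have density $1/2$ is announced in \cite{OA26a}, and the Birch and Swinnerton-Dyer formula in these ranks is announced in \cite{OA26b}.
Neither result is used in this paper.
\end{remark}

The proof of Theorem \ref{thm:count} uses the method of Gel'fond and Theodor Schneider, as does \cite{Ber82}.
Counting rational points on a transcendental curve by means of an auxiliary algebraic curve goes back to Bombieri and Pila \cite{BP89}, and bounds polynomial in the logarithmic height were found by Masser \cite{Mas11} and by Boxall and Jones \cite{BJ15}.
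For our purpose the exponent of $H$ is decisive.
We obtain the exponent one from two properties of the theta functions of the Tate curve: they grow very slowly on $\bC_{p}^{\times}$, and they satisfy a polynomial duplication formula.

In \S\ref{sec:tate}, we attach to each point with $h_{p}(P)=0$ an integral point on a fixed $p$-adic analytic curve.
In \S\ref{sec:count}, we count the integral points on this curve.
In \S\ref{sec:heegner}, we use Heegner points to find non-torsion points of $E^{d}(\bQ)$ whose N\'eron--Tate height is about $|d|^{1/2}$ on average.
The theorems are proved in \S\ref{sec:main}.
Appendix \ref{sec:appendix} contains the mean value estimate needed in \S\ref{sec:heegner}.

\section{The $p$-adic height on a Tate curve}\label{sec:tate}

In this section, we express the condition $h_{p}(P)=0$ in terms of theta functions.
Our references are \cite[Chapter V]{Sil94} for the Tate curve and \cite{MTT86,MT91,MST06} for heights.
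The absolute value on $\bC_{p}$ is normalized by $|p|_{p}=p^{-1}$.

\subsection{Theta functions}

By (a), there is $q\in p\bZ_{p}\setminus\{0\}$ such that $E$ is a quadratic twist over $\bQ_{p}$ of the Tate curve with parameter $q$.
We put
\[
\tau:=-\log|q|_{p}>0.
\]
There is a surjective homomorphism $\pi\colon\bC_{p}^{\times}\to E(\bC_{p})$ with kernel $q^{\bZ}$, and a constant $C\in\bQ_{p}^{\times}$, such that
\[
x(\pi(u))=C\Bigl(\frac1{12}+\sum_{n\in\bZ}\frac{q^{n}u}{(1-q^{n}u)^{2}}-2\sum_{n\geq1}\frac{nq^{n}}{1-q^{n}}\Bigr).
\]

\begin{definition}
We define
\begin{align*}
\beta(u)&:=C^{-1}(u-2+u^{-1})\prod_{n\geq1}\frac{(1-q^{n}u)^{2}(1-q^{n}u^{-1})^{2}}{(1-q^{n})^{4}},\\
\alpha(u)&:=x(\pi(u))\,\beta(u),
\end{align*}
and $\Theta(u):=(\alpha(u),\beta(u))$.
\end{definition}

The function $\beta$ has a double zero at each point of $q^{\bZ}$ and no other zero.
Hence both $\alpha$ and $\beta$ are Laurent series over $\bQ_{p}$ which converge on all of $\bC_{p}^{\times}$.
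We have $\alpha(1)=1$, and the product expansion gives
\begin{equation}\label{eq:quasi}
\Theta(u^{-1})=\Theta(u),\qquad \Theta(q^{R}u)=q^{-R^{2}}u^{-2R}\,\Theta(u)\quad(R\in\bZ).
\end{equation}
In particular, $\Theta(u)\neq(0,0)$ for every $u$.

For $n\geq1$, write $x(nP)=\phi_{n}(x)/\psi_{n}^{2}(x)$ in terms of the division polynomials.
Here $\phi_{n},\psi_{n}^{2}\in\bZ[x]$ have no common root, and their leading terms are $x^{n^{2}}$ and $n^{2}x^{n^{2}-1}$.
We put
\[
F_{n}(a,b):=\bigl(b^{n^{2}}\phi_{n}(a/b),\ b^{n^{2}}\psi_{n}^{2}(a/b)\bigr).
\]
This is a pair of integral forms of degree $n^{2}$ whose only common zero is $(0,0)$.

\begin{lemma}\label{lem:mult}
We have $\Theta(u^{n})=F_{n}(\Theta(u))$ for all $n\geq1$.
\end{lemma}

\begin{proof}
By \eqref{eq:quasi}, the function $\beta(u^{n})/\beta(u)^{n^{2}}$ is invariant under $u\mapsto qu$, so it is a rational function on $E$.
Its divisor is that of $\psi_{n}^{2}$.
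Since $\alpha(1)=1$, it is asymptotic to $n^{2}x^{n^{2}-1}$ at the origin.
Hence it equals $\psi_{n}^{2}(x)$.
This is the identity for the second coordinate.
Multiplying by $x(\pi(u^{n}))=\phi_{n}/\psi_{n}^{2}$ gives the identity for the first.
\end{proof}

\subsection{Points of height zero}\label{sec:height}

Let $\sigma$ be the Mazur--Tate sigma function of $(E,dx/2y)$.
For $u$ close to $1$, its expansion on the Tate curve is $\sigma(\pi(u))^{2}=\beta(u)$.
Let $S$ be the set of primes dividing $2p(4A^{3}+27B^{2})$.

We use the following standard description of $h_{p}$ (see \cite[Chapter II, \S\S4--5]{MTT86} and \cite{MST06}).
Let $Q$ be a non-torsion point with $x(Q)=a/b\in\bQ$ in lowest terms.
Suppose that $Q$ reduces to the origin at all places above $S$ and lies in a fixed small neighborhood of the origin at the places above $p$.
Then
\begin{equation}\label{eq:height}
h_{p}(Q)=\log_{p}\bigl(\sigma(Q)^{2}/b\bigr),
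\end{equation}
where $\log_{p}(p)=0$.
The formula of the references is a sum over the places of a field of definition of $Q$.
After division by the degree of that field it becomes \eqref{eq:height}, because $\sigma(Q)^{2}$ depends only on $x(Q)$.
Other normalizations of $h_{p}$ differ from ours by a non-zero constant, which does not matter here.

\begin{definition}
We put
\[
\cZ:=\bZ^{2}\cap\{\Theta(u)\mid u\in\bC_{p},\ |u|_{p}=1\},
\]
and we write $\cZ(H)$ for the set of $(a,b)\in\cZ$ with $\max\{|a|,|b|\}\leq e^{H}$.
\end{definition}

\begin{lemma}\label{lem:line}
A line through the origin contains at most one point of $\cZ$.
\end{lemma}

\begin{proof}
The line through $\Theta(u)$ determines $x(\pi(u))$.
For $|u|_{p}=1$ this determines $u$ up to inversion, and $\Theta(u^{-1})=\Theta(u)$.
\end{proof}

\begin{proposition}\label{prop:integral}
There are an integer $M\geq1$ and a constant $c_{1}\geq1$ with the following property.
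Let $H\geq1$, and let $P$ be a non-torsion point with $x(P)\in\bQ$, $\hh(P)\leq H$ and $h_{p}(P)=0$.
Then $x(MP)=a'/b'$ for some $(a',b')\in\cZ(c_{1}H)$.
\end{proposition}

\begin{proof}
For $\ell\in S$, let $k_{\ell}$ be the compositum of all quadratic extensions of $\bQ_{\ell}$.
This is a finite extension, so $E(k_{\ell})$ is compact, and $P\in E(k_{\ell})$ under every embedding.
We can therefore choose $M_{0}\geq1$, independently of $P$, such that \eqref{eq:height} applies to $Q:=M_{0}P$ and such that $Q=\pi(u)$ with $|u|_{p}=|\alpha(u)|_{p}=1$.

Write $x(Q)=a/b$ in lowest terms.
Then $p\mid b$, and so $p\nmid a$.
Since $x(\pi(u))\in\bQ_{p}$, every conjugate of $u$ over $\bQ_{p}$ equals $u$ or $u^{-1}$.
Hence $\Theta(u)\in\bQ_{p}^{2}$, and
\[
\zeta:=\beta(u)/b=\alpha(u)/a\in\bZ_{p}^{\times}.
\]
By \eqref{eq:height} we have $\log_{p}(\zeta)=M_{0}^{2}h_{p}(P)=0$.
Thus $\zeta^{m}=1$ for $m:=2(p-1)$, and Lemma \ref{lem:mult} gives
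\[
\Theta(u^{m})=F_{m}(\zeta a,\zeta b)=F_{m}(a,b)\in\bZ^{2}.
\]
Since $\log\max\{|a|,|b|\}=M_{0}^{2}\hh(P)+O(1)$, we can take $M:=mM_{0}$ and $(a',b'):=F_{m}(a,b)$.
\end{proof}

\section{Integral points on the theta curve}\label{sec:count}

In this section, we prove the following bound.

\begin{theorem}\label{thm:Z}
We have $\#\cZ(H)\ll H$ for $H\geq1$.
\end{theorem}

For a polynomial $G\in\bZ[a,b]$, we write $\deg G$ for its total degree and $\|G\|$ for the sum of the archimedean absolute values of its coefficients.
We abbreviate $F_{2}$ to $F$.

\subsection{A Schwarz lemma}

Let $g=\sum_{n}g_{n}u^{n}$ be a non-zero Laurent series converging on $\bC_{p}^{\times}$, and put
\[
m_{g}(t):=\max_{n}\,(\log|g_{n}|_{p}+nt).
\]
If $e^{t}\in|\bC_{p}^{\times}|_{p}$, then $m_{g}(t)$ is the maximum of $\log|g(u)|_{p}$ on the circle $|u|_{p}=e^{t}$.
The function $m_{g}$ is convex and piecewise linear.
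By the theory of Newton polygons, its slope increases at $t=0$ by the number of zeros of $g$ on $|u|_{p}=1$.
Hence, if $g$ has at least $n$ such zeros, then
\begin{equation}\label{eq:jensen}
m_{g}(t)+m_{g}(-t)-2m_{g}(0)\geq nt\qquad(t\geq0).
\end{equation}
We put $c_{2}:=\max\{0,m_{\alpha}(0),m_{\beta}(0)\}$.

\begin{lemma}\label{lem:schwarz}
Let $G\in\bZ[a,b]$ have degree $\delta\geq1$, and suppose that $G$ vanishes at $n\geq4\delta$ points of $\cZ$.
Then, for every $z\in\cZ$, we have
\[
\log|G(z)|_{p}\leq c_{2}\delta-\frac{\tau n^{2}}{32\delta}.
\]
\end{lemma}

\begin{proof}
Put $g:=G\circ\Theta$. We may assume that $g\neq0$.
Let $R\geq0$ be an integer.
By \eqref{eq:quasi}, both $m_{\alpha}(\pm R\tau)$ and $m_{\beta}(\pm R\tau)$ are at most $c_{2}+\tau R^{2}$.
Since $G$ has integral coefficients, we get $m_{g}(\pm R\tau)\leq\delta(c_{2}+\tau R^{2})$.
The series $g$ has at least $n$ zeros on the unit circle, so \eqref{eq:jensen} gives
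\[
m_{g}(0)\leq c_{2}\delta+\tau R\Bigl(\delta R-\frac n2\Bigr).
\]
Take $R:=\lfloor n/(4\delta)\rfloor$.
Then $\delta R\leq n/4$ and $R\geq n/(8\delta)$, which proves the lemma.
\end{proof}

\begin{remark}
This is where the hypothesis (a) is essential.
For functions which converge only on a disc, $n$ zeros give a gain which is linear in $n$.
Here the gain is of order $n^{2}/\delta$.
\end{remark}

\subsection{Curves invariant under duplication}

\begin{lemma}\label{lem:invariant}
Let $G\in\bQ[a,b]$ be irreducible, and suppose that $G$ divides $G\circ F$.
Then the curve $G=0$ is a union of lines through the origin.
\end{lemma}

\begin{proof}
The map $F\colon\bC^{2}\to\bC^{2}$ is finite and sends the curve $G=0$ into itself.
It therefore maps each irreducible component onto an irreducible component.
Hence there are a component $\Gamma$ and an integer $k\geq1$ such that $F^{k}(\Gamma)=\Gamma$, where $F^{k}$ is the $k$-th iterate.
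All components are conjugate over $\bQ$, so it suffices to show that $\Gamma$ is a line through the origin.

Let $\widetilde{\Gamma}$ be the smooth projective model of $\Gamma$, and let $f\colon\widetilde{\Gamma}\to\widetilde{\Gamma}$ be the map induced by $F^{k}$.
We write $e_{f}(v)$ for the ramification index of $f$ at $v\in\widetilde{\Gamma}$, and put
\[
\mu(v):=\max\{-\ord_{v}(a),-\ord_{v}(b)\}.
\]
The coordinates of $F^{k}$ are forms of degree $4^{k}$ with no common zero other than the origin.
This implies
\[
e_{f}(v)\,\mu(f(v))=4^{k}\mu(v).
\]
Thus $f$ maps the finite non-empty set $\{v\mid\mu(v)>0\}$ into itself.
After replacing $k$ by a multiple, we may assume that $f$ fixes a point $v$ of this set.
Then $e_{f}(v)=4^{k}$.

Suppose that $\Gamma$ is not a line through the origin.
Then $\xi:=(a:b)$ is a non-constant map $\widetilde{\Gamma}\to\bP^{1}$.
We have $\xi\circ f=\varphi\circ\xi$, where $\varphi\colon\bP^{1}\to\bP^{1}$ is defined by $\varphi\circ x=x\circ[2^{k}]$.
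Comparing ramification indices at the fixed point $v$, we obtain $e_{\varphi}(\xi(v))=e_{f}(v)=4^{k}$.
However, $[2^{k}]$ is unramified and $x\colon E\to\bP^{1}$ has degree $2$, so every ramification index of $\varphi$ is at most $2$.
This is a contradiction.
\end{proof}

\subsection{The auxiliary polynomial}

Fix $H\geq1$. For a non-zero polynomial $G\in\bZ[a,b]$, we put
\[
w(G):=\deg G+H^{-1}\log\|G\|.
\]

\begin{lemma}\label{lem:aux}
Let $n_{0}\geq1$ be an integer with $\#\cZ(H)\geq n_{0}$.
Then there is a polynomial $G\in\bZ[a,b]$, irreducible over $\bQ$ and of degree at most $2\sqrt{n_{0}}$, which vanishes at no fewer than $\sqrt{n_{0}}\,w(G)/16$ points of $\cZ(H)$.
\end{lemma}

\begin{proof}
Choose $n_{0}$ points of $\cZ(H)$, and put $L:=\lfloor2\sqrt{n_{0}}\rfloor$.
The number $D=(L+1)(L+2)/2$ of monomials of degree at most $L$ exceeds $2n_{0}$.
The values of these monomials at the chosen points are integers of absolute value at most $e^{LH}$.
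By Siegel's lemma, there is a non-zero polynomial $G_{0}\in\bZ[a,b]$ of degree at most $L$ which vanishes at the chosen points and whose coefficients are at most $De^{LH}$ in absolute value.
Since $\log D\leq2L$, we have $\log\|G_{0}\|\leq LH+4L$.

Write $G_{0}=cG_{1}\cdots G_{r}$, where $c\in\bZ$ and each $G_{i}\in\bZ[a,b]$ is irreducible over $\bQ$.
The Mahler measure $\mathrm{M}$ is multiplicative and satisfies $\mathrm{M}(G)\leq\|G\|\leq4^{\deg G}\mathrm{M}(G)$.
Therefore $\sum_{i}\log\|G_{i}\|\leq LH+6L$, and
\[
\sum_{i=1}^{r}w(G_{i})\leq8L\leq16\sqrt{n_{0}}.
\]
Let $n_{i}$ be the number of chosen points at which $G_{i}$ vanishes.
Since $\sum_{i=1}^{r}n_{i}\geq n_{0}$, there is an index $i$ with $n_{i}/w(G_{i})\geq\sqrt{n_{0}}/16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
By Lemma \ref{lem:mult}, there is a constant $c_{3}\geq1$, independent of $H$, such that
\begin{equation}\label{eq:double}
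F(\cZ(H))\subset\cZ(c_{3}H).
\end{equation}
Let $n_{0}$ be the least integer satisfying
\[
n_{0}\geq2^{12}\quad\text{and}\quad2^{-13}\tau n_{0}>c_{2}+c_{3}H.
\]
Then $n_{0}\ll H$. We show that $\#\cZ(H)\leq16n_{0}$.
We may assume that $\#\cZ(H)\geq n_{0}$.
Take $G$ as in Lemma \ref{lem:aux}, and put $\delta:=\deg G$ and $w:=w(G)\geq\delta$.
Then $G$ vanishes at $n\geq\sqrt{n_{0}}\,w/16\geq4\delta$ points of $\cZ$.

Let $z\in\cZ(c_{3}H)$. Since $n^{2}/\delta\geq2^{-8}n_{0}w$, Lemma \ref{lem:schwarz} gives
\[
\log|G(z)|_{p}\leq(c_{2}-2^{-13}\tau n_{0})w<-c_{3}Hw.
\]
On the other hand, $G(z)$ is an integer and
\[
|G(z)|\leq\|G\|e^{c_{3}H\delta}\leq e^{c_{3}Hw}.
\]
Every non-zero integer $m$ satisfies $|m|\,|m|_{p}\geq1$, and so $G(z)=0$.
Thus $G$ vanishes on the whole of $\cZ(c_{3}H)$.
By \eqref{eq:double}, both $G$ and $G\circ F$ vanish on $\cZ(H)$.

If $G$ does not divide $G\circ F$, then the two polynomials are coprime, and B\'ezout's theorem gives $\#\cZ(H)\leq4\delta^{2}\leq16n_{0}$.
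If $G$ divides $G\circ F$, then Lemmas \ref{lem:invariant} and \ref{lem:line} give $\#\cZ(H)\leq\delta\leq16n_{0}$.
\end{proof}

\section{Construction of points of small height from Heegner points}\label{sec:heegner}

In this section, we bound the height of a non-torsion point on each twist of analytic rank one.
The prime $p$ plays no role here.

\subsection{Two results on $L$-values}

Let $E'/\bQ$ be an elliptic curve of conductor $N'$, and put $N_{0}:=\mathrm{lcm}(8,N')$.
We call an integer $e$ \emph{admissible} for $E'$ if it is square-free, prime to $N'$ and congruent to $1$ modulo $4$.
Let $\chi_{e}$ be the associated quadratic character.
For admissible $e$, the twist $(E')^{e}$ has conductor $N'e^{2}$, and its root number is $\chi_{e}(-N')$ times that of $E'$.
Thus the root number depends only on $e\bmod N_{0}$ and on the sign of $e$.
It changes if we reverse the sign and keep the residue class.

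The first result is a consequence of the asymptotic formula for the first moment.

\begin{theorem}[{\cite[Proposition 2]{RS15}}]\label{thm:nonvanishing}
Fix a sign and a residue class modulo $N_{0}$ of admissible integers for which the root number is $+1$.
Then $L((E')^{e},1)\neq0$ for infinitely many admissible $e$ with this sign and in this class.
\end{theorem}

The second is the Gross--Zagier formula for ring class characters, in the explicit form due to Cai, Shu and Tian.

\begin{theorem}[{\cite[Theorem 1.1]{CST14}}]\label{thm:GZ}
There is a constant $c(E')>0$ with the following property.
Let $K$ be an imaginary quadratic field of discriminant $D_{K}$ in which all prime factors of $N'$ split.
Let $\chi$ be a quadratic ring class character of $K$ of conductor $c$ prime to $N'$.
Then there is a point $P_{\chi}\in E'(\overline{\bQ})$, on which $\Gal(\overline{\bQ}/K)$ acts through $\chi$, such that
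\[
\hh(P_{\chi})=c(E')\,u_{c}^{2}\sqrt{|D_{K}|c^{2}}\;L'(E'/K,\chi,1).
\]
Here $u_{c}\in\{1,2,3\}$ is half the number of units of the order of conductor $c$.
\end{theorem}

\subsection{Heights of the points $P_{d}$}

\begin{proposition}\label{prop:point}
For every $d\in\cD(X)$, there is a non-torsion point $P_{d}\in E^{d}(\bQ)$ such that
\[
\hh(P_{d})\ll|d|^{1/2}|L'(E^{d},1)|.
\]
Moreover, we have
\[
\sum_{d\in\cD(X)}\hh(P_{d})^{2}\ll X^{2+\varepsilon}.
\]
\end{proposition}

\begin{proof}
Let $N$ be the conductor of $E$.
Write $d=d_{1}e$, where $d_{1}$ is a positive or negative divisor of $2N$, and $e$ is prime to $2N$ and congruent to $1$ modulo $4$.
Then $e$ is admissible for $E':=E^{d_{1}}$, and $E^{d}=(E')^{e}$.
There are finitely many choices for $d_{1}$, for $e\bmod N_{0}$ and for the sign of $e$, so we may fix them.

The root number of $(E')^{e}$ is $-1$.
By Theorem \ref{thm:nonvanishing}, we can fix an admissible integer $e_{0}\neq1$ such that
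\[
e_{0}\equiv e\pmod{N_{0}},\qquad e_{0}e<0,\qquad L((E')^{e_{0}},1)\neq0.
\]
The group $(E')^{e_{0}}(\bQ)$ is finite by \cite{Kol90}.
Finitely many values of $d$ affect only the implied constant, so we may assume that $|e|>|e_{0}|$.

Put $K:=\bQ(\sqrt{e_{0}e})$.
It is imaginary, and all prime factors of $N'$ split in it because $e_{0}e\equiv e^{2}\pmod{N_{0}}$.
Let $\chi:=\chi_{e}\circ\mathrm{N}_{K/\bQ}$ be the quadratic character of $K$ which cuts out the biquadratic field $K':=\bQ(\sqrt{e},\sqrt{e_{0}})$.
It is trivial on the id\`eles of $\bQ$, so it is a ring class character, say of conductor $c$.
The representation induced from $\chi$ is $\chi_{e}\oplus\chi_{e_{0}}$.
Hence $|D_{K}|c^{2}=|e_{0}e|$, which is prime to $N'$, and
\[
L'(E'/K,\chi,1)=L((E')^{e_{0}},1)\,L'(E^{d},1)\neq0.
\]
Theorem \ref{thm:GZ} now gives a point $P_{\chi}\in E'(K')$ with
\[
0<\hh(P_{\chi})\ll|d|^{1/2}|L'(E^{d},1)|.
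\]

Let $\gamma$ be the generator of $\Gal(K'/\bQ(\sqrt{e}))$.
The generator of $\Gal(K'/K)$ acts on $P_{\chi}$ by $-1$.
Therefore
\[
P_{d}:=P_{\chi}+\gamma P_{\chi}\in(E')^{e}(\bQ)\quad\text{and}\quad P_{\chi}-\gamma P_{\chi}\in(E')^{e_{0}}(\bQ).
\]
The second point is torsion, so $\hh(P_{d})=4\hh(P_{\chi})$.
The N\'eron--Tate height is invariant under isomorphisms over $\overline{\bQ}$, and so this proves the first assertion.
The second follows from the first and Lemma \ref{lem:moment}, applied to the finitely many curves $E'$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:count}}\label{sec:proof1}

Let $P$ be one of the points to be counted.
By Proposition \ref{prop:integral} and Theorem \ref{thm:Z}, there are at most $\#\cZ(c_{1}H)\ll H$ possibilities for $x(MP)$.
Each of them comes from at most $2M^{2}$ points $P$. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof2}

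Put $n:=\#\cB(X)$, and suppose that $n\geq1$.
For $d\in\cB(X)$, let $P_{d}$ be the point of Proposition \ref{prop:point}.
Since $E^{d}(\bQ)$ has rank one and $h_{p}$ is degenerate on it, we have $h_{p}(P_{d})=0$.
The points $P_{d}$ are pairwise distinct, because $y(P_{d})\in\sqrt{d}\,\bQ^{\times}$.

By the second assertion of Proposition \ref{prop:point}, there is a number $H$ with
\[
1\leq H\ll X^{1+\varepsilon}n^{-1/2}
\]
such that $\hh(P_{d})\leq H$ for at least half of the integers $d\in\cB(X)$.
Theorem \ref{thm:count} then gives
\[
n\ll H\ll X^{1+\varepsilon}n^{-1/2}.
\]
Hence $n\ll X^{2/3+\varepsilon}$. \qed

\begin{remark}\label{rem:lindelof}
The Lindel\"of hypothesis implies $L'(E^{d},1)\ll|d|^{\varepsilon}$.
By the first assertion of Proposition \ref{prop:point}, one can then take $H\ll X^{1/2+\varepsilon}$, and one obtains $\#\cB(X)\ll X^{1/2+\varepsilon}$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:many}}\label{sec:proof3}

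By (a), some quadratic twist of $E$ has multiplicative reduction at $p$.
Whether a further admissible twist is split or non-split at $p$ depends only on its residue class, and its root number can be adjusted by the sign.
Hence Theorem \ref{thm:nonvanishing} provides a quadratic twist $E'$ of $E$ with non-split multiplicative reduction at $p$ and $L(E',1)\neq0$.

Let $N'$ be the conductor of $E'$.
Let $\mathcal{E}$ be the set of negative square-free integers which are squares of units modulo $4N'$.
Every $e\in\mathcal{E}$ is admissible for $E'$ and is a square in $\bQ_{p}$.
Thus $(E')^{e}$ has root number $-1$ and non-split multiplicative reduction at $p$.
Fix a non-zero smooth function $\Phi\geq0$ with compact support in $(0,1)$.
Iwaniec proved in \cite{Iwa90} that
\[
\sum_{e\in\mathcal{E}}L'((E')^{e},1)\,\Phi(|e|/Y)\sim c_{4}Y\log Y\qquad(Y\to\infty)
\]
with $c_{4}\neq0$.
By the Cauchy--Schwarz inequality and Lemma \ref{lem:moment}, there are $\gg Y^{1-\varepsilon}$ integers $e\in\mathcal{E}$ with $|e|\leq Y$ and $L'((E')^{e},1)\neq0$.
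(This deduction is due to Perelli and Pomyka{\l}a \cite{PP97}.)

Taking $Y$ to be a small constant multiple of $X$, we obtain $\gg X^{1-\varepsilon}$ integers $d\in\cD(X)$ such that $E^{d}$ has non-split multiplicative reduction at $p$.
We may assume that $\varepsilon<1/6$.
By Theorem \ref{thm:main}, only $o(X^{1-\varepsilon})$ of these integers lie in $\cB(X)$. \qed

\appendix

\section{Remarks on the second moment}\label{sec:appendix}

The following estimate is a well-known consequence of the quadratic large sieve (compare \cite{PP97}).
We include a proof, since we need it for both signs and all admissible residue classes.

\begin{lemma}\label{lem:moment}
Let $E'/\bQ$ be an elliptic curve. Then
\[
\sum_{e}|L'((E')^{e},1)|^{2}\ll_{E',\varepsilon}X^{1+\varepsilon},
\]
where $e$ runs over the admissible integers with $|e|\leq X$ for which $(E')^{e}$ has root number $-1$.
\end{lemma}

\begin{proof}
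Heath-Brown proved in \cite[Theorem 1]{HB95} that, for all complex numbers $z_{n}$,
\begin{equation}\label{eq:HB}
\sum_{m\leq U}\Bigl|\sum_{n\leq V}z_{n}\Bigl(\frac nm\Bigr)\Bigr|^{2}\ll_{\varepsilon}(UV)^{\varepsilon}(U+V)\sum_{n\leq V}|z_{n}|^{2},
\end{equation}
where $m$ and $n$ run over odd square-free positive integers.
In what follows, $\varepsilon$ may change from line to line.

Write $L(E',s)=\sum_{n}a_{n}n^{-s}$, so that $a_{n}\ll n^{1/2+\varepsilon}$, and put
\[
S_{e}(t):=\sum_{n\geq1}\frac{a_{n}\chi_{e}(n)}{n}\exp(-nt).
\]
Since the root number is $-1$, the functional equation gives
\[
L'((E')^{e},1)=2\int_{2\pi/(|e|\sqrt{N'})}^{\infty}S_{e}(t)\,\frac{dt}{t}.
\]
For $t\geq1$ we have $S_{e}(t)\ll\exp(-t)$.
By Minkowski's inequality, it therefore suffices to show that
\[
\Bigl(\sum_{e}|S_{e}(t)|^{2}\Bigr)^{1/2}\ll X^{1/2+\varepsilon}
\qquad\text{for}\quad\frac{2\pi}{X\sqrt{N'}}\leq t\leq1.
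\]

In this range, the terms with $n>X^{1+\varepsilon}$ contribute $O(1)$ to $S_{e}(t)$.
In the other terms we write $n=2^{i}n_{1}n_{2}^{2}$, with $i\in\{0,1\}$ and $n_{1}$ odd and square-free.
Since $e\equiv1\pmod4$, we have $\chi_{e}(n_{1})=\bigl(\frac{n_{1}}{|e|}\bigr)$.
Also $|\chi_{e}(2^{i}n_{2}^{2})|\leq1$.
For fixed $i$ and $n_{2}$, the inequality \eqref{eq:HB} shows that the sum over $n_{1}$, as a function of $e$, has $\ell^{2}$-norm $\ll X^{1/2+\varepsilon}/n_{2}$.
Summing over $i$ and over $n_{2}\leq X^{1+\varepsilon}$ gives the required bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ban26} B.~S.~Banwait, \emph{Second derivatives of $p$-adic $L$-functions and the Shafarevich--Tate group of rank-two CM elliptic curves}, preprint, arXiv:2609.08431.

\bibitem{BDGP96} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996).

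\bibitem{Ber82} D.~Bertrand, \emph{Valeurs de fonctions th\^eta et hauteurs $p$-adiques}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. \textbf{22}, Birkh\"auser, 1982.

\bibitem{BP89} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989).

\bibitem{BJ15} G.~Boxall and G.~Jones, \emph{Rational values of entire functions of finite order}, Int. Math. Res. Not. (2015).

\bibitem{BD20} A.~Burungale and D.~Disegni, \emph{On the non-vanishing of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, Ann. Inst. Fourier \textbf{70} (2020).

\bibitem{CST14} L.~Cai, J.~Shu and Y.~Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory \textbf{8} (2014).

\bibitem{CLTZ15} J.~Coates, Y.~Li, Y.~Tian and S.~Zhai, \emph{Quadratic twists of elliptic curves}, Proc. Lond. Math. Soc. \textbf{110} (2015).

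\bibitem{Dis17} D.~Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves}, Compos. Math. \textbf{153} (2017).

\bibitem{Dis20} D.~Disegni, \emph{On the $p$-adic Birch and Swinnerton-Dyer conjecture for elliptic curves over number fields}, Kyoto J. Math. \textbf{60} (2020).

\bibitem{GZ86} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986).

\bibitem{HB95} D.~R.~Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995).

\bibitem{Iwa90} H.~Iwaniec, \emph{On the order of vanishing of modular $L$-functions at the critical point}, S\'em. Th\'eor. Nombres Bordeaux (2) \textbf{2} (1990).

\bibitem{Kol90} V.~A.~Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift, Vol.~II, Progr. Math. \textbf{87}, Birkh\"auser, 1990.

\bibitem{Mas11} D.~Masser, \emph{Rational values of the Riemann zeta function}, J. Number Theory \textbf{131} (2011).

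\bibitem{MST06} B.~Mazur, W.~Stein and J.~Tate, \emph{Computation of $p$-adic heights and log convergence}, Doc. Math., Extra Vol. (2006).

\bibitem{MT91} B.~Mazur and J.~Tate, \emph{The $p$-adic sigma function}, Duke Math. J. \textbf{62} (1991).

\bibitem{MTT86} B.~Mazur, J.~Tate and J.~Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. \textbf{84} (1986).

\bibitem{OA26a} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint (2026), github.com/openai/math.

\bibitem{OA26b} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint (2026), github.com/openai/math.

\bibitem{PP97} A.~Perelli and J.~Pomyka{\l}a, \emph{Averages of twisted elliptic $L$-functions}, Acta Arith. \textbf{80} (1997).

\bibitem{RS15} M.~Radziwi{\l}{\l} and K.~Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015).

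\bibitem{Sch82} P.~Schneider, \emph{$p$-adic height pairings I}, Invent. Math. \textbf{69} (1982).

\bibitem{Sil94} J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Grad. Texts in Math. \textbf{151}, Springer, 1994.

\bibitem{Wut04} C.~Wuthrich, \emph{On $p$-adic heights in families of elliptic curves}, J. London Math. Soc. \textbf{70} (2004).

\end{thebibliography}

\end{document}
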